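\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Comp}{\mathcal{K}}
\newcommand{\Calk}{\mathcal{Q}}
\newcommand{\Hils}{\mathcal{H}}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}

\title{Finite summability of the K-homology\\ of classifiable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

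This article has two main results. The K-homology of a unital classifiable C*-algebra is finitely summable, with one dense subalgebra and one exponent for all classes. If the algebra is stably finite, then all classes even come from finitely summable spectral triples.

A C*-algebra is \emph{classifiable} iff it is separable, simple, nuclear, $\mathcal Z$-stable, and satisfies the Universal Coefficient Theorem (UCT).

\begin{theorem}\label{main}
Let $A$ be a unital classifiable C*-algebra. There is a dense $*$-subalgebra $\mathcal A\subset A$ with the following properties.
\begin{enumerate}
\item[(i)] Each class in $K^0(A)$ or $K^1(A)$ is represented by a Fredholm module that is $187$-summable on $\mathcal A$.
\item[(ii)] If $A$ is stably finite, then each class is represented by a unital spectral triple that is $79$-summable on $\mathcal A$.
\end{enumerate}
\end{theorem}

A classifiable algebra is stably finite or purely infinite. Connes \cite{Connes89} shows that a non-zero, unital, finitely summable spectral triple yields a tracial state. Hence (ii) fails for every non-zero class of a purely infinite algebra. Thus the theorem decides completely which classes of a unital classifiable algebra have finitely summable bounded or unbounded representatives.

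Finite summability is the hypothesis under which the character formula of Connes \cite{Connes85} applies. The \emph{finite summability problem} asks whether it can be achieved within a given K-homology class, on some dense subalgebra. Goffeng and Mesland \cite{GM} show that it cannot always be achieved for a direct sum of algebras of functions on spheres of unbounded dimension. According to the recent account in \cite{DGL}, this is the only known counterexample for bounded cycles.

Positive answers are known for several special families: AF-algebras \cite{Rave}, Cuntz--Krieger algebras \cite{GM}, algebras attached to hyperbolic groups \cite{EN}, and Ruelle algebras of Smale spaces \cite{Ger}. Deeley, Goffeng, and Lorenzo \cite{DGL} take up the problem for spectral triples and solve it for actions of finitely generated nilpotent groups on finite CW-complexes. Their method needs polynomial growth. They ask for finitely summable bounded cycles in situations where no unbounded ones exist. Theorem~\ref{main} provides these for all unital UCT Kirchberg algebras. It provides spectral triples, for instance, for all free minimal actions of countably infinite elementary amenable groups on finite dimensional compact metrizable spaces, whatever the growth of the group. These crossed products are classifiable by \cite{KN}.

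The central idea comes from Meyer's Chern--Connes character for Fredholm modules without summability conditions \cite[Section~3.4]{Meyer}. He starts from an infinite chain of homotopies between cyclic cocycles. Their sum diverges. He performs the $n$th homotopy only on the complement of a finite rank projection $p_n$. There all commutators from a given compact set are small, and the modified series defines an analytic cocycle.

We apply this cut-off to the cycles themselves. If $A$ is the closure of an increasing union of subalgebras $A_j$, then a class on $A$ amounts to a sequence of cycles for the $A_j$, joined by homotopies. We have no control over the Lipschitz constants and matrix sizes of these homotopies. However, we may carry out the $j$th homotopy outside a finite rank projection that is chosen after these numbers are known. The resulting cycle is finitely summable provided the homotopies depend on a bounded number of parameters.

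Section~\ref{sec:tame} introduces the filtrations for which this works. Section~\ref{sec:summable} contains the construction; see Section~\ref{sec:outline} for an outline. Section~\ref{sec:infinite} reduces the purely infinite case to it by means of an algebra of Kumjian \cite{Kumjian}. Three technical proofs are deferred to the appendix.

The exponents are certainly not optimal. The subalgebra $\mathcal A$ is obtained through the classification theorem and is not canonical, unlike those in the articles quoted above. We say nothing about reduced C*-algebras of higher rank lattices, for which Puschnigg \cite{Puschnigg} obstructs finite summability on the group algebra.

\section{Tame filtrations}\label{sec:tame}

This preparatory section fixes notation and isolates two properties of the building blocks of classifiable algebras. Their spaces of matrix representations are semialgebraic, and their K-homology is visible in families of matrix representations with boundedly many parameters.

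\subsection{Cycles and products}

Let $\Comp$ be the algebra of compact operators on $\ell^2$, with $\Mat_n\subset\Comp$ the upper left corner. Let $\Calk(\Hils)$ be the Calkin algebra of $\Hils$, and let $SC:=C_0(\R)\otimes C$. All homomorphisms preserve the involution. Representations may be degenerate.

A Fredholm module $(\Hils,\pi,F)$ with $F=F^*$ is \emph{$p$-summable on $\mathcal A$} iff $F^2-1$ and $[F,\pi(a)]$, $a\in\mathcal A$, lie in the Schatten ideal $\ell^p$. The usual doubling trick then allows us to assume $F^2=1$. A spectral triple $(\Hils,\pi,D)$ is \emph{$p$-summable on $\mathcal A$} iff $(1+D^2)^{-1/2}\in\ell^p$ and each $\pi(a)$, $a\in\mathcal A$, preserves the domain of $D$ and has bounded commutator with $D$.

We use the basic properties of Kasparov theory \cite{Blackadar,HR}. Products are written $x\cdot y$ from left to right, omitting identity factors. If $C$ is separable and nuclear, a homomorphism $\tau\colon C\to\Calk(\Hils)$ has a class $[\tau]\in\KK_1(C,\C)$.

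We need the following form of Paschke duality. Let $\pi$ represent $A$ on $\Hils$, let $\tilde\tau\colon R\to\Calk(\Hils)$ commute with $\pi(A)$, and put $\tau(r\otimes a):=\tilde\tau(r)\pi(a)$. Represent $y\in K_*(R)$ by a self-adjoint invertible matrix over the unitization of $R$, which is odd for a grading if $y\in K_1(R)$. Let $F$ be a self-adjoint lifting of its image under $\tilde\tau$, odd in the graded case. Then
\begin{equation}\label{paschke}
y\cdot[\tau]=\pm[(\pi,\operatorname{sign}F)]\in K^*(A).
\end{equation}

\subsection{The width of a C*-algebra}

For $m\ge1$ and $i\ge0$, let
\[
k(C;m,i):=\varinjlim_n\,[S^mC,\;C_0(\R^{m+i},\Mat_n)]
=\varinjlim_n\,\pi_{m+i}\Hom(S^mC,\Mat_n).
\]
This is an Abelian group, and its addition is also induced by direct sums. There are natural maps\[
\sigma\colon k(C;m,i)\to k(C;m+1,i),\qquad
c\colon k(C;m,i)\to\KK(C,C_0(\R^i))
\]
with $c\sigma=c$. The first is suspension. The second takes the Kasparov class and desuspends it.

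\begin{definition}
A separable nuclear C*-algebra $C$ has \emph{width at most $w\ge1$} iff, for all $m,i\ge w$, the map $c$ on $k(C;m,i)$ is surjective and $\sigma^w$ annihilates its kernel.
\end{definition}

For homomorphisms $\beta_0,\beta_1\colon F\to E$, let
\[
M(\beta_0,\beta_1):=\{(f,a)\in C([0,1],E)\oplus F\mid f(0)=\beta_0(a),\ f(1)=\beta_1(a)\}.
\]

\begin{lemma}\label{width}
\begin{enumerate}
\item[(a)] Let $Z$ be a finite complex of dimension at most $d\ge1$. A unital C*-algebra Morita equivalent to $C(Z)$ has width at most $d$.
\item[(b)] If $E$ and $F$ have width at most $w$, then $M(\beta_0,\beta_1)$ has width at most $2w+6$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:width}.

\subsection{Definition and examples}

If $G$ is a finite generating set of $C$, then $\rho\mapsto(\rho(g))_{g\in G}$ identifies $\Hom(C,\Mat_n)$ with a compact subset $\Rep_n(G)\subset\Mat_n^G$.

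\begin{definition}
A \emph{tame filtration of width $w$} on a unital C*-algebra $A$ is a sequence of finite sets $1\in G_1\subset G_2\subset\cdots\subset A$ such that the algebras $A_j:=C^*(G_j)$ have dense union and, for all $j$:
\begin{enumerate}
\item[(T1)] the irreducible representations of $A_j$ are finite dimensional;
\item[(T2)] the sets $\Rep_n(G_j)$ are semialgebraic;
\item[(T3)] $A_j$ has width at most $w$.
\end{enumerate}
\end{definition}

Such an algebra $A$ is separable and nuclear.

\begin{example}\label{commutative}
A compact metrizable space $X$ of dimension at most $d\ge1$ is a projective limit of polyhedra of dimension at most $d$ with surjective piecewise linear maps. This is Freudenthal's theorem \cite[Section~1.13]{Engelking}. The coordinate functions of the polyhedra give a tame filtration of width $d$ on $C(X)$.
\end{example}

A \emph{block} is an algebra $M(\beta_0,\beta_1)$ with unital $\beta_0,\beta_1$, finite dimensional $E$, and $F=P\,\Mat_l(C(Z))\,P$. Here $Z$ is a finite, possibly disconnected complex of dimension at most $3$, and $P$ is a nowhere vanishing projection. Blocks have width at most $12$ by Lemma~\ref{width}.

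We use the following outcome of the classification program. The models are due to Elliott \cite{Elliott} and Gong, Lin, and Niu \cite[Part~I, \S13]{GLN}; see also \cite[\S2]{Li}. That they exhaust the class is proved in \cite{GLN,EGLN,TWW,CETWW}.

\begin{theorem}\label{models}
Every stably finite unital classifiable C*-algebra is an inductive limit of blocks with injective unital connecting maps. Every simple, weakly unperforated, stably finite unital Elliott invariant is the invariant of such an algebra.
\end{theorem}

The connecting maps are merely continuous on the spectra, so that they have to be perturbed. This is done in Appendix~\ref{app:perturb} and gives:

\begin{proposition}\label{tame}
A simple inductive limit of blocks with injective unital connecting maps has a tame filtration of width $12$.
\end{proposition}

\section{Finite summability for tame filtrations}\label{sec:summable}

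Throughout this section, $A$ carries a tame filtration $(G_j)$ of width $w$, and $\mathcal A$ is the $*$-algebra generated by $\bigcup G_j$.

\begin{theorem}\label{summable}
Each class in $K^*(A)$ is represented by a Fredholm module and by a unital spectral triple that are $(6w+7)$-summable on $\mathcal A$.
\end{theorem}

With Theorem~\ref{models} and Proposition~\ref{tame}, this proves Theorem~\ref{main} for stably finite algebras. It also applies to Example~\ref{commutative}. Thus infinite dimension is unavoidable in a unital commutative counterexample.

\subsection{Outline of the proof}\label{sec:outline}

Let $m:=2w$, $B:=S^mA$, and $B_j:=S^mA_j$. The rational functions
\[
b_0(x):=(1+x_1^2+\dots+x_m^2)^{-1},\qquad b_k(x):=x_kb_0(x)\quad(1\le k\le m)
\]
generate $C_0(\R^m)$. Hence $\tilde G_j:=\{b_k\otimes g\mid 0\le k\le m,\ g\in G_j\}$ generates $B_j$. Let $|z|$ denote the maximum norm on $\R^N$.

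\begin{definition}
A \emph{slow family} consists of radii $1\le R_1<R_2<\cdots$ tending to infinity and homomorphisms $h_z\colon B_j\to\Comp$ for $z\in\R^N$, $R_j\le|z|<R_{j+1}$, such that:
\begin{enumerate}
\item[(S1)] $h_z$ takes values in $\Mat_n$ for some $n\le|z|/2$;
\item[(S2)] for $g\in\tilde G_j$, the map $z\mapsto h_z(g)$ is locally Lipschitz on $|z|\ge R_j$, with local Lipschitz constant at most $|z|^{-1/2}$.
\end{enumerate}
We put $h_z:=0$ for $|z|<R_1$.
\end{definition}

For $b$ in the $*$-algebra generated by $\bigcup\tilde G_j$ and fixed $v\in\Z^N$, (S2) implies
\begin{equation}\label{variation}
\|h_z(b)-h_{z-v}(b)\|=O(|z|^{-1/2}).
\end{equation}
For $b\in B_j$, multiplication by $h_z(b)$ is an operator $h(b)$ on $\ell^2(\Z^N,\ell^2)$, well-defined up to finite rank. Let $u^v$ be the shift by $v$, regarded also as a character of $\T^N$. By \eqref{variation}, we get a homomorphism
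\[
\tau_h\colon B\otimes C(\T^N)\to\Calk\bigl(\ell^2(\Z^N,\ell^2)\bigr),\qquad b\otimes u^v\mapsto h(b)u^v .
\]
Its domain is $R\otimes A$ with $R:=C_0(\R^m)\otimes C(\T^N)$.

Theorem~\ref{summable} follows at once from two statements.

\begin{theorem}\label{stepI}
For each $x\in K^*(A)$ there are $N\le3w+2$, a slow family $h$ on $\R^N$, and $y\in K_*(R)$ with $x=y\cdot[\tau_h]$.
\end{theorem}

\begin{theorem}\label{stepII}
Let $h$ be a slow family on $\R^N$ and $y\in K_*(R)$. Then $y\cdot[\tau_h]$ is represented by a Fredholm module and by a unital spectral triple that are $(2N+3)$-summable on $\mathcal A$.
\end{theorem}

The first is proved in three steps. We represent $x$ by an infinite chain of Lipschitz homotopies. The cut-off turns the chain into a slow family. Then we pass from $\R^N$ to the lattice $\Z^N$. The second theorem is a direct construction in Section~\ref{sec:triple}.

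\subsection{Chains of homotopies}

Let $x\in K^\epsilon(A)$. Choose $i\in\{w,w+1\}$ with $i\equiv\epsilon\bmod2$. Put $N:=m+i+1$ and $J:=C_0(\R^N,\Comp)$.

We use a mapping telescope, in the spirit of \cite{Dadarlat}. Let $B_0:=0$ and
\[
T:=\{b\in C([0,\infty],B)\mid b(t)\in B_j\text{ whenever }t\le j+1,\ j\ge0\}.
\]
Let $T_0$ be the kernel of evaluation at $\infty$. The homotopy $b(t)\mapsto b(\min\{s,t\})$ contracts $T$. Hence the class $\partial\in\KK_1(B,T_0)$ of the extension $T_0\rightarrowtail T\twoheadrightarrow B$ is invertible.

Let $\beta\in\KK_m(\C,C_0(\R^m))$ be the Bott class, and let $\delta\in\KK_N(J,\C)$ be the Dirac class. Both are invertible. Our choice of $i$ makes the degrees match, so that
\begin{equation}\label{decompose}
x=\beta\cdot\partial\cdot\eta\cdot\delta\qquad\text{for some }\eta\in\KK_0(T_0,J).
\end{equation}

A \emph{chain} is a family of homomorphisms $h_z\colon B_j\to\Comp$ for $j\ge1$, $j\le|z|<j+1$, with two properties. For $b\in B_j$, the map $z\mapsto h_z(b)$ is continuous on $|z|\ge j$. And on each bounded set of parameters, all $h_z$ take values in one $\Mat_n$. A chain defines a homomorphism
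\[
H\colon T\to C_b(\R^N,\Comp),\qquad H(b)(z):=h_z\bigl(b(|z|)\bigr),
\]
where $H(b)(z):=0$ for $|z|\le1$. It maps $T_0$ to $J$.

\begin{lemma}\label{chain}
There is a chain with $[H|_{T_0}]=\eta$.
\end{lemma}

\begin{proof}
Evaluation at the points $j+1$ gives an extension
\[
\bigoplus_{j\ge1}C_0((j,j+1),B_j)\rightarrowtail T_0\twoheadrightarrow\bigoplus_{j\ge1}B_j .
\]
Identify the sphere $|z|=1$ with the one-point compactification of $\R^{m+i}$. Polar coordinates embed $(j,j+1)\times\R^{m+i}$ into $\R^N$. This identifies the restriction of $\eta$ to the $j$th summand of the ideal with a class $\eta_j\in\KK(A_j,C_0(\R^i))$. Sliding $(j,j+1)$ to $(j+1,j+2)$ shows that $\eta_{j+1}$ restricts to $\eta_j$.

By (T3), $\eta_j=c(f_j)$ for some $f_j\in k(A_j;w,i)$, and $\sigma^wf_j=\sigma^wf_{j+1}|_{A_j}$. Represent $\sigma^wf_j$ by a map from the sphere $|z|=j$ to $\Hom(B_j,\Mat_n)$ for suitable $n$. Fill in the shell $j\le|z|\le j+1$ by a homotopy from this map to the restriction of the next one. This gives a chain whose class has the same restriction to the ideal as $\eta$.

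By exactness, $\eta-[H|_{T_0}]$ is pulled back from a family
\[
(\ell_j)\in\KK\Bigl(\bigoplus B_j,J\Bigr)=\prod\KK(A_j,C_0(\R^{i+1})).
\]
Let $U_j$ be an open ball with closure in the open shell $j<|z|<j+1$. By (T3), $\ell_j$ is represented by a homomorphism $B_j\to C_0(U_j,\Mat_n)$ for some $n$. Add it to the chain as a direct summand on $U_j$, interleaving the coordinates of $\ell^2\oplus\ell^2$.

This adds to $H$ the homomorphism whose value at $z\in U_j$ is $\ell_j(z)(b(|z|))$. Moving the argument of $b$ from $|z|$ to $j+1$ deforms it to the pull back of $(\ell_j)$. Thus the new chain has class $\eta$.
\end{proof}

The following lemma is proved in Appendix~\ref{app:lipschitz}.

\begin{lemma}\label{lipschitz}
Let $Y$ be a compact polyhedron and $X$ a compact semialgebraic set. Each continuous map $Y\to X$ is homotopic to a semialgebraic Lipschitz map. Each homotopy between two semialgebraic Lipschitz maps is homotopic, relative to its end points, to a Lipschitz homotopy.
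\end{lemma}

A homomorphism $B_j\to\Mat_n$ is unitarily equivalent to a direct sum of a zero representation and representations $\mathrm{ev}_s\otimes\rho$ with $s\in\R^m$ and unital $\rho$. Hence (T2) and the Tarski--Seidenberg theorem show that $\Rep_n(\tilde G_j)$ is semialgebraic. Restriction from $B_{j+1}$ to $B_j$ is a coordinate projection, so that it preserves semialgebraic Lipschitz maps.

Now apply Lemma~\ref{lipschitz} to the chain, first on the spheres $|z|=j$ and then on the shells between them. This changes $H|_{T_0}$ by a homotopy. Consequently, we may assume that $z\mapsto h_z(g)$ is Lipschitz on $j\le|z|\le j+1$ for all $g\in\tilde G_j$.

\subsection{The cut-off}\label{sec:cutoff}

Let $R_j$ be radii with $R_1\ge1$ and $R_{j+1}>2R_j$, to be fixed below. Let $r\colon\R^N\to\R^N$ be the radial map that acts on $|z|$ as follows. It maps $[0,R_1]$ linearly onto $[0,1]$, maps $[R_j,2R_j]$ linearly onto $[j,j+1]$, and is constant on $[2R_j,R_{j+1}]$. Put
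\[
h'_z:=h_{r(z)}|_{B_j}\qquad\text{for }R_j\le|z|<R_{j+1}.
\]
Thus the $j$th homotopy takes place only beyond the radius $R_j$.

On $R_j\le|z|\le R_{j+1}$, the local Lipschitz constant of $r$ is at most $(2j+4)/|z|$. Hence that of $z\mapsto h'_z(g)$, $g\in\tilde G_j$, is at most $L_j/|z|$, and $h'_z$ takes values in $\Mat_{n_j}$. \emph{The numbers $L_j$ and $n_j$ depend only on the chain and not on the radii.} We may therefore choose
\[
R_j\ge\max\{L_j^2,\,2n_j\}.
\]
Since the sets $\tilde G_j$ increase, $h'$ is then a slow family.

The map $r$ is properly homotopic to the identity. Hence $H':=r^*\circ H$ still has class $\eta$ on $T_0$. From now on we omit the primes.

\subsection{Passing to the lattice}

Push out the telescope extension along $H$. This gives $J\rightarrowtail\mathcal E\twoheadrightarrow B$ with
\[
\mathcal E:=\{(f,b)\in C_b(\R^N,\Comp)\oplus B\mid f-H(\tilde b)\in J\},
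\]
where $\tilde b\in T$ is any lifting of $b$. Its class is $\partial_{\mathcal E}=\partial\cdot\eta$.

By \eqref{decompose}, Theorem~\ref{stepI} follows from the next lemma, with $y=\pm\beta\otimes\kappa$. The lemma is a version of Roe's pairing between coarse indices and the Higson corona \cite{Roe}. We need it as an identity in K-homology and therefore include a proof.

\begin{lemma}
There is $\kappa\in K_*(C(\T^N))$ with $\partial_{\mathcal E}\cdot\delta=\kappa\cdot[\tau_h]$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ act on $L^2(\R^N,\ell^2)$ by multiplication. Let $\Sigma$ be the algebra of continuous functions on the radial compactification of $\R^N$, acting by Fourier multipliers. Let $\Sigma_0:=C_0(\R^N)\subset\Sigma$. Then $J\Sigma_0$ consists of compact operators, and $J$ commutes with $\Sigma$ modulo compact operators.

We claim that the latter also holds for $\mathcal E$. The unital algebra $\Sigma$ is generated by the multipliers $s_l(\xi)=\xi_l(1+\xi\cdot\xi)^{-1/2}$. Their convolution kernels $K_l$ satisfy $\int|v|\,|K_l(v)|\,dv<\infty$. Hence $\|[s_l,f]\|\le C\operatorname{Lip}(f)$. By (S2), $\mathcal E$ is generated by $J$ and by bounded Lipschitz functions whose local Lipschitz constant tends to $0$ at infinity. Such a function is the sum of an element of $J$ and a function with arbitrarily small Lipschitz constant. The claim follows.

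Multiplication therefore defines a class $\omega\in\KK_1(Y,\C)$ for the algebra $Y:=(\mathcal E\otimes\Sigma)/(J\otimes\Sigma_0)$. There is an extension
\[
\bigl(J\otimes C(S^{N-1})\bigr)\oplus(B\otimes\Sigma_0)\rightarrowtail Y\twoheadrightarrow B\otimes C(S^{N-1}).
\]
By naturality, the two components of its class are induced by $\partial_{\mathcal E}$ and by the class $\partial_\Sigma$ of $\Sigma_0\rightarrowtail\Sigma\twoheadrightarrow C(S^{N-1})$. Let $\omega_1,\omega_2$ be the restrictions of $\omega$ to the two summands of the ideal. Exactness gives
\[
\partial_{\mathcal E}\cdot\omega_1=\pm\,\partial_\Sigma\cdot\omega_2 .
\]

The class $\omega_1$ is that of the extension of pseudodifferential operators of order $0$ on $\R^N$. Its product with the Clifford symbol $s\in K_*(C(S^{N-1}))$ is $\pm\delta$. Therefore
\[
\partial_{\mathcal E}\cdot\delta=\kappa'\cdot\omega_2,\qquad\kappa':=\pm s\cdot\partial_\Sigma\in K_*(\Sigma_0).
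\]

Write $L^2(\R^N)=\ell^2(\Z^N)\otimes L^2([0,1]^N)$ and let $\mathcal R:=C(\T^N)\otimes\Comp(L^2[0,1]^N)$. This algebra contains $\Sigma_0$ because it contains all convolutions with test functions. Any $f\in\mathcal E$ has variation tending to $0$ at infinity. Hence its product with an element of $\mathcal R$ changes by a compact operator if we replace $f$ on each unit cube by its value at a vertex.

It follows that $\omega_2$ is the restriction of the class of $\tau_h\otimes\mathrm{id}_{\Comp}$ on $B\otimes\mathcal R$. Let $\kappa$ be the image of $\kappa'$ in $K_*(\mathcal R)\cong K_*(C(\T^N))$. Then $\kappa'\cdot\omega_2=\kappa\cdot[\tau_h]$.
\end{proof}

\subsection{Construction of the spectral triple}\label{sec:triple}

We prove Theorem~\ref{stepII}. In this section, $z$ runs through $\Z^N$.

\paragraph{The representation.}
Let $V_z:=\C^{|z|}\subset\ell^2$. If $|z|<R_1$, let $\Hils_z:=V_z$ with the zero representation of $A$. Otherwise, define $j(z)$ by $R_{j(z)}\le|z|<R_{j(z)+1}$. The representation $h_z$ determines a representation $\bar h_z$ of $A_{j(z)}$ on $V_z$. It vanishes on the null space of $h_z$ and satisfies
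\[
\bar h_z(a)\,h_z(e\otimes1)=h_z(e\otimes1)\,\bar h_z(a)=h_z(e\otimes a),\qquad e\in C_0(\R^m).
\]

Each irreducible representation of $A_k$ is contained in the restriction of an irreducible representation of $A_{k+1}$. By (T1), there are thus finite dimensional Hilbert spaces
\[
V_z=\Hils_{z,j(z)}\subset\Hils_{z,j(z)+1}\subset\cdots
\]
with representations of $A_k$ on $\Hils_{z,k}$, beginning with $\bar h_z$, each contained in the restriction of the next. The completion $\Hils_z$ of their union carries a representation of $A$. Let $\pi$ be the direct sum of these representations on $\Hils:=\bigoplus\Hils_z$.

\begin{warning}
This step uses that $A_k$ is a subalgebra of $A_{k+1}$. It is the reason why Appendix~\ref{app:perturb} takes care to keep the connecting maps injective.
\end{warning}

\paragraph{The weight.}
Define a self-adjoint operator $\Lambda\ge1$ on $\Hils$. On $V_z$ it is the scalar $(1+|z|)^{1/2}$. On $\Hils_{z,k}\ominus\Hils_{z,k-1}$ it is a scalar $\lambda_{z,k}\ge1$. As in the construction of Christensen and Ivan \cite{CI} for AF-algebras, we choose these scalars so large that
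\[
\sum_{z,k}\lambda_{z,k}^{-1}\dim\Hils_{z,k}<\infty .
\]
Since $\sum_z|z|(1+|z|)^{-p/2}$ converges for $p>2N+2$, we have $\Lambda^{-1}\in\ell^{2N+3}$.

Let $a\in A_j$. Then $[\Lambda,\pi(a)]$ vanishes on $\Hils_z$ if $j(z)\ge j$. On each of the finitely many other summands, it is zero or supported in $\Hils_{z,j}$. Hence it is bounded.

\paragraph{The phase.}
Regard $\bigoplus V_z$ as a subspace of both $\ell^2(\Z^N,\ell^2)$ and $\Hils$. By (S1), $\tau_h$ is supported on this subspace modulo compact operators. Thus we may view $\tau_h$ as a map to $\Calk(\Hils)$ without changing its class. Let $\tilde\tau(\rho):=\tau_h(\rho\otimes1)$ for $\rho\in R$.

Let $e$ be a polynomial in $b_0,\dots,b_m$ without constant term, and let $v\in\Z^N$. Let $W$ be the compression of $h(e\otimes1)u^v$ to $\bigoplus V_z$, extended by zero to $\Hils$. It lifts $\tilde\tau(e\otimes u^v)$. The commutator $[\Lambda,W]$ is bounded because $(1+|z|)^{1/2}$ is Lipschitz.

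Let $a\in G_j\cup G_j^*$. For large $|z|$, the only non-zero entry of $[W,\pi(a)]$ in the row $z$ maps $V_{z-v}$ to $V_z$. It is equal to
\[
\bigl(h_z(e\otimes1)-h_{z-v}(e\otimes1)\bigr)\,\bar h_{z-v}(a)
+h_{z-v}(e\otimes a)-h_z(e\otimes a).
\]
Both $e\otimes1$ and $e\otimes a$ lie in the $*$-algebra generated by $\tilde G_j$. Hence this entry is $O(|z|^{-1/2})$ by \eqref{variation}. The remaining entries live on a finite sum of spaces $\Hils_{z,k}$. Thus $[W,\pi(a)]\Lambda$ is bounded, and the same holds for $W^*$.

For large $|z|$, the entry of $\pi(a)W$ is $h_z(e\otimes a)$. So $\tilde\tau(\rho)$ commutes with $\pi(a)$ in $\Calk(\Hils)$, and their product is $\tau_h(\rho\otimes a)$. By density this holds for all $\rho\in R$, $a\in A$. We are therefore in the situation of \eqref{paschke}.

The elements $e\otimes u^v$ span a dense $*$-subalgebra of $R$. We may represent $\pm y$ by a self-adjoint invertible matrix over its unitization. Replace $\Hils$, $\pi$, and $\Lambda$ by the corresponding finite multiples. We obtain a self-adjoint Fredholm operator $F$ such that $(\pi,\operatorname{sign}F)$ represents $y\cdot[\tau_h]$ and
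\begin{equation}\label{estimates}
[\Lambda,F]\quad\text{and}\quad[F,\pi(a)]\Lambda\quad\text{are bounded for all }a\in\mathcal A.
\end{equation}
Here the Leibniz rule extends the estimate from generators to $\mathcal A$. All these operators preserve the domain of $\Lambda$. In the graded case, $F$ is odd and $\Lambda$ is even.

\paragraph{The Dirac operator.}
The properties \eqref{estimates} pass to resolvents of $F$. Since $F$ is Fredholm, they pass by contour integration to its positive, negative, and null spectral projections $Q_+,Q_-,Q_0$. The projection $Q_0$ has finite rank.

Let $F':=Q_+-Q_-=\operatorname{sign}F$. Then $[F',\pi(a)]=[F',\pi(a)]\Lambda\cdot\Lambda^{-1}\in\ell^{2N+3}$. This gives the required Fredholm module.

Next let
\[
\Lambda':=Q_+\Lambda Q_++Q_-\Lambda Q_-+Q_0\Lambda Q_0,\qquad D:=F'\Lambda'.
\]
The operator $\Lambda'\ge1$ is a bounded perturbation of $\Lambda$ and commutes with $Q_\pm$ and $Q_0$. Hence $D$ is self-adjoint on the domain of $\Lambda$, has phase $F'$, and has resolvent in $\ell^{2N+3}$. It is odd in the graded case. The commutator
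\[
[D,\pi(a)]=[F',\pi(a)]\Lambda'+F'[\Lambda',\pi(a)]
\]
is bounded for $a\in\mathcal A$.

Finally, $[D,\pi(1)]$ is bounded. Up to a bounded perturbation, $D$ is thus the direct sum of its compressions to $\pi(1)\Hils$ and to the complement. The first summand is a unital spectral triple with the same class and the same summability. This proves Theorem~\ref{stepII} and finishes the proof of Theorem~\ref{summable}.

\section{Purely infinite algebras}\label{sec:infinite}

It remains to prove Theorem~\ref{main}(i) for a unital UCT Kirchberg algebra $A$. Call a C*-algebra \emph{good} iff it has a dense $*$-subalgebra on which every K-homology class has a $187$-summable Fredholm module. We construct successively three good algebras with the K-theory of $A$ and then identify $A$ with a corner of the last one.

\subsection{Prescribing the K-theory}

By Theorem~\ref{models}, there is a stably finite unital classifiable algebra $A'$ with a unique trace and
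\[
K_0(A')=\Z\oplus K_1(A),\qquad[1]=(1,0),\qquad K_1(A')=K_0(A).
\]
Here a non-zero element of $K_0(A')$ is positive iff its first coordinate is strictly positive. Let
\[
I:=\{f\in C([0,1],A')\mid f(0)\in\C1,\ f(1)=0\}.
\]
The exact sequence for $SA'\rightarrowtail I\twoheadrightarrow\C$ shows that $K_*(I)\cong K_*(A)$.

Let $(G_j)$ be a tame filtration of width $12$ on $A'$. The functions $1$, $t$, and $t(1-t)g$ for $g\in G_j$ generate the algebra of functions $[0,1]\to C^*(G_j)$ with scalar end points. This is an algebra $M(\beta_0,\beta_1)$ with $F=\C^2$ and $E=C^*(G_j)$. It has width at most $30$ by Lemma~\ref{width}. Its representations on $\C^n$ are sums of a zero representation, of the two characters at the end points, and of representations $\rho\circ\mathrm{ev}_t$. So (T1) and (T2) hold as well.

Thus the unitization $I^+$ has a tame filtration of width $30$. It is good by Theorem~\ref{summable}. Since $K^*(I^+)\to K^*(I)$ is surjective, $I$ is good, with some dense subalgebra $\mathcal I$.

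Represent the Cuntz algebra $\mathcal O_2$ unitally on $\ell^2$, and let
\[
C:=I\otimes\Comp+1\otimes\mathcal O_2\subset I^+\otimes\mathcal B(\ell^2).
\]
This is a split extension of $\mathcal O_2$ by $I\otimes\Comp$. It is unital, separable, and nuclear, and the corner embedding $I\to C$ is a KK-equivalence.

Let $(\Hils,\pi,F)$ be a $187$-summable Fredholm module over $\mathcal I$ with $F^2=1$. Then $(\Hils\otimes\ell^2,\pi^+\otimes\mathrm{id},F\otimes1)$ is a Fredholm module over $C$ with a unital representation. It restricts to the given class on $I$. The operator $F\otimes1$ commutes with $\mathcal O_2$ and has commutators in $\ell^{187}$ with $\mathcal I\otimes\Mat_n$ for all $n$. Hence $C$ is good.

\subsection{Kumjian's algebra}

Choose a faithful unital representation $\rho$ of $C$ on a separable Hilbert space $L$ whose range contains no non-zero compact operator. Let $\mathcal O$ be the Toeplitz--Pimsner algebra of the Hilbert bimodule $L\otimes C$. It is generated by $C$ and by the creation operators $T_\xi$ of the vectors $\xi\otimes1$, $\xi\in L$. Kumjian \cite{Kumjian} shows that $\mathcal O$ equals the Cuntz--Pimsner algebra and is a unital Kirchberg algebra. The inclusion $C\to\mathcal O$ is a KK-equivalence \cite{Pimsner}. In particular, $\mathcal O$ satisfies the UCT.

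Let $(\Hils,\pi,F)$ be one of the modules over $C$ constructed above. The Fock representation of $\mathcal O$ induced by $\pi$ acts on
\[
\bigoplus_{n\ge0}L^{\otimes n}\otimes\Hils .
\]
The operator $T_\xi$ tensors with $\xi$ on the left. An element $a\in C$ acts by $\pi(a)$ for $n=0$ and by $\rho(a)$ on the first tensor factor for $n\ge1$.

Hence $1\otimes F$ commutes with all $T_\xi$, and its commutator with $a$ is $[F,\pi(a)]$, placed in the summand $n=0$. We get a Fredholm module over $\mathcal O$ that is $187$-summable on a dense subalgebra independent of the module. Its restriction to $C$ is the given module plus a degenerate one. Thus $\mathcal O$ is good.

The elements of $\mathcal O$ that have commutators in $\ell^{187}$ in all these modules form a dense $*$-subalgebra, closed under holomorphic functional calculus. Since $\mathcal O$ is purely infinite and simple, this subalgebra contains a non-zero projection $q$ whose class corresponds to $[1_A]$ under $K_*(\mathcal O)\cong K_*(A)$. By the Kirchberg--Phillips theorem \cite[Chapter~8]{Rordam}, $A\cong q\mathcal Oq$.

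The inclusion of this full corner is a KK-equivalence, and compression by $q$ preserves $187$-summability. Hence $A$ is good. The proof of Theorem~\ref{main} is complete.

\appendix
\section{Appendices}

\subsection{The width of mapping cones}\label{app:width}

We prove Lemma~\ref{width}. Both $k(C;m,i)$ and $\KK(C,C_0(\R^i))$ are homotopy functors for homomorphisms $C\to\Mat_l(C')$, and corner embeddings act as the identity. Hence width is invariant under homotopy equivalence and under Morita equivalence of unital algebras.

\paragraph{Proof of (a).}
Segal \cite{Segal} shows that $\pi_l\varinjlim_n\Hom(C_0(X\setminus\{*\}),\Mat_n)$ is the $l$th reduced connective K-homology group of a finite connected pointed complex $X$. The map to Kasparov theory is the natural map to periodic K-homology; see also \cite[\S3]{DN}.

Take for $X$ the $m$-fold suspension of $Z$ with a disjoint base point. Then $c$ becomes the map $ku_i(Z)\to K_i(Z)$. It is bijective for $i\ge\dim Z$ by the Atiyah--Hirzebruch spectral sequence.

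\paragraph{Proof of (b).}
Since $k(SC;m,i)=k(C;m+1,i-1)$, passing from $C$ to $SC$ or back raises a bound for the width by at most $1$.

Let $g\colon C\to C'$ be a homomorphism with mapping cone $C_g$. Consider the Puppe sequence \cite{CS}
\[
SC\xrightarrow{Sg}SC'\xrightarrow{\ \iota\ }C_g\xrightarrow{\ q\ }C\xrightarrow{\ g\ }C'.
\]
Each of the first three arrows is the projection from the mapping cone of the next arrow, up to homotopy equivalence and reversal of the suspension coordinate. Apply $k(-;m,i)$ and denote the resulting complex by
\[
X_1\to X_2\to X_3\to X_4\to X_5,
\]
so that $X_1$ belongs to $C'$ and $X_3$ to $C_g$. The corresponding sequence of Kasparov groups is exact.

We claim that the complex is exact up to one application of $\sigma$. It suffices to check this at $X_2$. Absorb $S^m$ into the algebras, and let $f\colon C\to D$ be a homomorphism with $fq$ null-homotopic. Concatenate the null-homotopy with the image under $f$ of the path coordinate. This defines a homomorphism from the cone of $q$ to $SD$ whose restriction to $SC$ is homotopic to $Sf$. The cone of $q$ is homotopy equivalent to $SC'$, and the inclusion of $SC$ corresponds to $Sg$ up to reversal. Hence $Sf$ factors through $Sg$ up to homotopy, as claimed.

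Now assume that $C$ and $C'$ have width at most $v-1$, so that all four outer algebras have width at most $v$. Let $m\ge2v+1$ and $i\ge v$.

Let $\zeta$ be a Kasparov class for $C_g$. Lift its restriction to $SC'$ to an element $x_4\in X_4$ with $m-v-1$ suspensions. The image of $x_4$ in $X_5$ lies in the kernel of $c$, so that $\sigma^v$ annihilates it. Hence $\sigma^{v+1}x_4$ is the image of some $x_3\in X_3$. The class $\zeta-c(x_3)$ comes from $C$ and therefore from $X_2$. Thus $c$ is surjective on $X_3$.

Let $x_3\in X_3$ satisfy $c(x_3)=0$. Its image in $X_4$ is annihilated by $\sigma^v$. Hence $\sigma^{v+1}x_3$ is the image of some $x_2\in X_2$. The class $c(x_2)$ comes from $C'$. Subtracting the image of an element of $X_1$, we achieve $c(x_2)=0$. Then $\sigma^vx_2=0$, so that $\sigma^{2v+1}x_3=0$. Consequently, $C_g$ has width at most $2v+1$.

Finally, let $M:=M(\beta_0,\beta_1)$. An element of the cone of the projection $M\to F$ is a pair of paths $f$ in $E$ and $\gamma$ in $F$, with $f$ joining $\beta_0\gamma(0)$ to $\beta_1\gamma(0)$ and $\gamma(1)=0$. Concatenating the reverse of $\beta_0\gamma$, then $f$, then $\beta_1\gamma$ is a homotopy equivalence from this cone to $SE$. By the Puppe sequence, $SM$ is homotopy equivalent to the cone of a homomorphism $SF\to SE$. Take $v=w+2$ above. Then $SM$ has width at most $2w+5$, and $M$ has width at most $2w+6$. \qed

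\subsection{Lipschitz homotopies}\label{app:lipschitz}

We prove Lemma~\ref{lipschitz}. Ohmoto and Shiota \cite{OS} show that each compact semialgebraic set has a semialgebraic triangulation of class $C^1$. In particular, there is a semialgebraic Lipschitz homeomorphism $\kappa\colon K\to X$ from a compact polyhedron. For continuous $f\colon Y\to X$, compose $\kappa$ with a simplicial approximation of $\kappa^{-1}f$. This proves the first assertion.

Compact polyhedra are Lipschitz neighborhood retracts. Hence nearby Lipschitz maps into a polyhedron are Lipschitz homotopic. For the same reason, a homotopy between Lipschitz maps into a polyhedron can be made Lipschitz relative to its end points.

Let $f\colon Y\to X$ be semialgebraic and Lipschitz, and put $u:=\kappa^{-1}f$. Triangulate the graph of $u$ in the same way. We get a polyhedron $L$ and a homeomorphism $\theta\colon L\to Y$ such that $\theta$ and $u\theta$ are Lipschitz. Let $q\colon Y\to L$ be a close piecewise linear approximation of $\theta^{-1}$. Then $\theta q$ is Lipschitz homotopic to the identity. Hence $f$ is Lipschitz homotopic to $f\theta q=\kappa\circ(u\theta q)$, and $u\theta q$ is Lipschitz.

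Given a homotopy between two such maps, prolong it at both ends by these Lipschitz homotopies. The result is $\kappa$ composed with a homotopy between Lipschitz maps into $K$. Make the latter Lipschitz relative to its end points, and then traverse the two prolongations backwards. This proves the second assertion. \qed

\subsection{Perturbing the connecting maps}\label{app:perturb}

We prove Proposition~\ref{tame}. Let $A=\varinjlim C_n$ be as in the statement.

For each block, realize $Z$ as a polyhedron and replace $P$ by a nearby semialgebraic projection. This does not change the algebra up to isomorphism. The maps $\beta_0,\beta_1$ are sums of evaluations at finitely many points of $Z$, which we call \emph{attaching points}. The irreducible representations of the block are the evaluations at points of $Z$ and at interior points of finitely many intervals, one for each simple summand of $E$.

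Call $(f,a)$ \emph{semialgebraic} iff $f$ and $a$ are semialgebraic maps. A block is generated by finitely many such elements. Indeed, $F$ is generated by the products of $P$ with the coordinate functions and by the compressions $Pe_{kl}P$ of the matrix units. Extend these to $[0,1]$ by linear interpolation, and add the functions $t(1-t)e$ and $t^2(1-t)e$ for the matrix units $e$ of $E$. For any finite generating set $G$ of semialgebraic elements, $\Rep_n(G)$ is semialgebraic by the Tarski--Seidenberg theorem.

Let $\dim C_n\le3$ be the maximum of the dimensions of $Z$ and of the intervals. Passing to a subsequence, we may assume that it is a constant $d$. If $d=0$, all elements are semialgebraic and there is nothing to perturb. So let $d\ge1$.

\begin{lemma}\label{perturb}
Let $G$ be a finite generating set of semialgebraic elements of $C:=C_n$, and let $\varepsilon>0$. For large $n'$, let $\varphi\colon C\to C':=C_{n'}$ be the connecting map. Then there is an injective unital homomorphism $\psi\colon C\to C'$ such that $\psi(g)$ is semialgebraic and $\|\psi(g)-\varphi(g)\|<\varepsilon$ for all $g\in G$.
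\end{lemma}

\begin{proof}
Triangulate $Z$ and the intervals finely. We require that $P$ has a semialgebraic trivialization over each maximal closed simplex $\Delta$, and that the elements of $G$ oscillate by less than $\varepsilon/3$ on $\Delta$ in this trivialization. Omit those $\Delta$ that are isolated attaching points; their evaluations occur in the evaluations at the ends of the intervals.

For each remaining $\Delta$, choose a non-zero $e_\Delta\in C$ that is annihilated by all irreducible representations except those in the open simplex. Since $A$ is simple, all $\varphi(e_\Delta)$ are full in $C'$ for large $n'$. We mark the data of $C'$ by primes. Choose an interior point $y_0$ of a $d$-simplex of $Z'$ or of an interval of $C'$ that is not an attaching point. Then $\varphi(e_\Delta)(y_0)\ne0$ for all $\Delta$.

\emph{First we make $\varphi$ semialgebraic.} Its component in $F'$ is a continuous map $Z'\to\Rep_{l'}(G)$. Triangulate the target and use simplicial approximation to replace it by a nearby semialgebraic map $z\mapsto\rho_z$. The projection $\rho_z(1)$ is close to $P'(z)$. Conjugate by the unitary polar part of
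\[
P'(z)\rho_z(1)+(1-P'(z))(1-\rho_z(1)),
\]
which is semialgebraic and close to $1$. Then $\rho_z(1)=P'(z)$.

On the intervals, $\varphi$ consists of paths in spaces of unital representations. Their prescribed end points have moved slightly. These spaces are homeomorphic to compact polyhedra, by semialgebraic maps. Hence there are nearby semialgebraic paths with the new end points. We obtain a unital homomorphism $\psi_1$ with $\psi_1(G)$ semialgebraic. We take it within $\varepsilon/3$ of $\varphi$ on $G$, and so close that still $\psi_1(e_\Delta)(y_0)\ne0$.

\emph{Next we make it constant near $y_0$.} Trivialize $P'$ semialgebraically near $y_0$, if $y_0\in Z'$. Compose $\psi_1$ with a piecewise linear map that is the identity outside a small neighborhood of $y_0$ and collapses a $d$-cube $Q$ to $y_0$. This changes the images of $G$ by less than $\varepsilon/3$. On $Q$, the new family of representations is a constant $\rho$. For each $\Delta$, it is unitarily equivalent to $\mathrm{ev}_{x_\Delta}\oplus\rho_\Delta$ with $x_\Delta\in\Delta$, because $\rho(e_\Delta)\ne0$.

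\emph{Finally we restore injectivity.} Choose disjoint $d$-cubes $Q_\Delta\subset Q$. Since $d\ge\max\{1,\dim\Delta\}$, there are piecewise linear surjections $\gamma_\Delta\colon Q_\Delta\to\Delta$ that map the boundary of $Q_\Delta$ to $x_\Delta$. At $y\in Q_\Delta$, replace $\rho$ by $\mathrm{ev}_{\gamma_\Delta(y)}\oplus\rho_\Delta$, using the fixed unitary equivalence and the trivialization over $\Delta$. This changes the images of $G$ by less than $\varepsilon/3$ and keeps them semialgebraic.

The boundary conditions of $C'$ are untouched. Every irreducible representation of $C$ occurs in some evaluation of the resulting homomorphism $\psi$. Hence $\psi$ is injective.
\end{proof}

Apply Lemma~\ref{perturb} inductively. At each step, let the next set $G$ consist of $1$, of $\psi(G)$, and of semialgebraic generators of the next block. A homomorphism that is close enough to $\varphi$ on $G$ is close to it on any prescribed finite set. Hence we can choose the tolerances so small that the old and new inductive systems are approximately intertwined. Their limits are then isomorphic \cite[Section~2.3]{Rordam}.

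The new connecting maps are injective, so that the sets $G$ become an increasing sequence in $A$ whose members generate blocks. They satisfy (T1) and (T2) by construction and (T3) by Lemma~\ref{width}. \qed

\end{document}
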